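\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}

\subjclass[2020]{Primary: 46B03, 03E35; Secondary: 46B26, 47A53}
\keywords{Primary Banach space, $\ell_\infty/c_0$, lifting theorem, open colouring, Fredholm index}

\begin{document}

\title{The primariness of $\ell_\infty/c_0$ is independent of ZFC}
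\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drewnowski and Roberts proved in 1991 that $\ell_\infty/c_0$ is primary under the continuum hypothesis. We show that this is not a theorem of ZFC: consistently, $\ell_\infty/c_0$ is the direct sum of two subspaces neither of which is isomorphic to it. The proof reduces every operator on $\ell_\infty/c_0$, in a suitable model, to a matrix that lives in a larger model, and then compares Fredholm indices. No large cardinals are used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and organisation}

A Banach space $Z$ is \emph{primary} if $Z=X\oplus Y$ implies $X\simeq Z$ or $Y\simeq Z$. Proofs of primariness usually have two parts. A factorisation argument shows that one summand contains a complemented copy of $Z$. Pe{\l}czy\'nski's decomposition method then finishes the proof, provided that $Z$ is isomorphic to an infinite sum of copies of itself. See \cite{AK} for a recent account.

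Whether $Z=\ell_\infty/c_0$ is primary was asked by Leonard and Whitfield \cite{LW}. Drewnowski and Roberts \cite{DR} carried out the first part in ZFC, and the second under the continuum hypothesis (CH), which gives $Z\simeq\ell_\infty(Z)$. Brech and Koszmider \cite{BK} showed that this isomorphism can fail, and Dow \cite{Dow} showed that it fails under the proper forcing axiom. These results block the known proof, but they do not produce a bad decomposition. To our knowledge the question has remained open in ZFC. We settle it as follows.

\begin{theorem}\label{th:main}
If ZFC is consistent, then so is ZFC together with the following statement. The real space $\ell_\infty/c_0$ has a decomposition $X\oplus Y$ in which $X$ contains a complemented copy of $\ell_\infty/c_0$, but none of the spaces $X^n$ and $Y^n$, $n\geq1$, is isomorphic to $\ell_\infty/c_0$.
\end{theorem}

\begin{corollary}
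Over either scalar field, the primariness of $\ell_\infty/c_0$ is independent of ZFC. Consistently, $\ell_\infty/c_0$ also fails the Schroeder--Bernstein property.
\end{corollary}

\begin{proof}
The space is primary under CH \cite{DR}. Theorem~\ref{th:main} with $n=1$ gives the opposite in the real case. It also gives two non-isomorphic spaces, $X$ and $\ell_\infty/c_0$, each complemented in the other. As real spaces, the complexifications of $X$, $Y$ and $\ell_\infty/c_0$ are isomorphic to $X^2$, $Y^2$ and $\ell_\infty/c_0$. So the complex case follows by taking $n=2$.
\end{proof}

The main work is a structure theorem for arbitrary operators. An \emph{$\eps$-lifting} of an operator is a matrix that approximates it within $\eps$ on a large family of sets of coordinates; see Definition~\ref{def:lifting}.

\begin{theorem}\label{th:lifting}
Let $W\subseteq W'$ be the models of Proposition~\ref{prop:models}. Every operator on $\ell_\infty/c_0$ in $W$ has an $\eps$-lifting in $W'$, for every $\eps>0$.
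\end{theorem}

\begin{remark}
Lifting theorems for $\mathcal P(\omega)/\mathrm{fin}$ go back to Shelah \cite{Sh}. We borrow the use of open colourings on tree-like families from Veli\v ckovi\'c \cite{Ve}, and the use of the Kalton--Roberts theorem from Farah \cite{Fa}. For linear maps, the closest results known to us are those of Koszmider and Rond\'on \cite{KoR}, for restricted classes of automorphisms of $\ell_\infty/c_0$, and of McKenney and Vignati \cite{MV}, for maps that respect the coordinate structure. Our projection comes from a tie-point of $\beta\omega\sm\omega$; see \cite{Ve,DS}. Fredholm index obstructions to isomorphism appear in the work of Gowers and Maurey \cite{GM}.
\end{remark}

\subsection{Organisation and proof strategy}

Our reduction shares an ingredient with the scheme by which Acuaviva \cite[Sections~3 and~6]{Ac} proved vector-valued sums to be primary, but we reach the opposite conclusion. That scheme has two ingredients. First, disjointly supported vectors in a sup-normed space can be added with arbitrary signs, so their images can interfere only a little at any one coordinate. Secondly, a selection principle, which for uncountable sums is Hajnal's free set theorem, removes the interference for many coordinates at once. What remains is a small perturbation of a diagonal operator.

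Here the first ingredient is inequality \eqref{eq:interference}. Two open colouring dichotomies drive the rest of our reduction. What remains is a small perturbation of a matrix with finite rows and columns, and such a matrix can have a Fredholm index.

Section~\ref{sec:prelim} lists the properties that we need of three models $W\subseteq W'\subseteq W''$. The counterexample lives in $W$. Its projection is essentially multiplication by a set $C$ that belongs only to $W'$. Section~\ref{sec:local} reduces an operator to a matrix on a suitable set of coordinates, and Section~\ref{sec:global} glues these matrices. An isomorphism $\ell_\infty/c_0\to X$ then yields a Fredholm operator $c_0\to c_0(C)$. Changing one bit of $C$ changes its index, which contradicts a symmetry of $W'$. The models are constructed in Section~\ref{sec:forcing}, and Section~\ref{sec:final} collects some questions.

\section{Notation and preliminary results}\label{sec:prelim}

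From now on scalars are real and $Z=\ell_\infty/c_0$. We identify $k\in\omega$ with $\{0,\dots,k-1\}$. We write $1_a$ both for an indicator function and for multiplication by it. A graph on a Polish space is \emph{open} if its edge relation is open. A set is a \emph{clique} if all its pairs are edges, and \emph{independent} if none is. The closure of an independent set in an open graph is independent. Besides standard facts about forcing and Baire category, we use two results.

\begin{theorem}[Kalton--Roberts \cite{KR}]\label{th:KR}
Let $F$ be a real function on an algebra of sets, with $F(\varnothing)=0$ and $|F(x\cup y)-F(x)-F(y)|\leq\delta$ for disjoint $x,y$. Then $F$ is uniformly within $45\delta$ of a finitely additive function.
\end{theorem}

\begin{theorem}[Todor\v cevi\'c {\cite[Theorem~4.4]{To}}]\label{th:To}
Assume CH. If a separable metric space with an open graph is not a countable union of independent sets, then some ccc poset of size $\aleph_1$ adds an uncountable clique to it.
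\end{theorem}

\subsection{Grids and trees}

A \emph{grid} is a sequence of successive nonempty finite intervals, called \emph{blocks}, divided into consecutive \emph{groups}, with $j$ blocks in the $j$-th group. A set $a\subseteq\omega$ is \emph{thick} for the grid if the number of blocks of the $j$-th group contained in $a$ tends to infinity. Every thick set contains infinitely many disjoint thick sets.

A \emph{tree} is a family $(I_s)_{s\in2^{<\omega}}$ of disjoint finite sets whose \emph{branches} $a_r=\bigcup_{s\subset r}I_s$, $r\in2^\omega$, are infinite. Distinct branches have finite intersection. Every thick set $a$ contains a tree all of whose branches are thick. Indeed, choose $d_j\to\infty$ so that $a$ contains at least $4^{d_j}$ blocks of the $j$-th group for large $j$, and share these blocks evenly among the nodes of length $d_j$.

Given a tree, put
\[
\Omega=\{(r,x):r\in2^\omega,\ x\subseteq a_r\}.
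\]
Enumerating each branch identifies $\Omega$ with $2^\omega\times2^\omega$. Points $(r,x)$ and $(r',x')$ are \emph{compatible} if $r\neq r'$ and $x\cap a_{r'}=x'\cap a_r$. This is an open graph, and every nonempty open set contains an edge. Hence its independent sets are nowhere dense.

\subsection{Three models}

Elements of the model $W$ will be called \emph{old}. A model containing $W$ is \emph{rich} if, in that model, every comeagre subset of $2^\omega$ has an old point. The same then holds for nonempty open subsets of $2^\omega$ and for $\omega^\omega$.

\begin{proposition}\label{prop:models}
The constructible universe has ccc extensions $W\subseteq W'\subseteq W''$, with a set $C\subseteq\omega$ in $W'$, that have the following properties.
\begin{enumerate}[label=\textup{(M\arabic*)},leftmargin=*]
\item\label{M1} In $W$ there are a P-point ultrafilter $\U$ and a map assigning to each $u\in\U$ a set that differs finitely from $C\sm u$. For some $u\in\U$ this set is infinite.
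\item\label{M2} Every function $\omega\to\omega$ in $W'$ is dominated by an old one.
\item\label{M3} If $W'\models\varphi(C)$, where the formula $\varphi$ has old parameters, then $W'\models\varphi(C\triangle\{k\})$ for some $k$.
\item\label{M4} The models $W'$ and $W''$ are rich. Every real of $W''$ lies in a generic extension of $W'$ by a poset $\mathbb K$ such that all $\mathbb K\times\mathbb K$-extensions of $W'$ are rich.
\item\label{M5} In $W''$, fix an old tree and a Polish space $\Pi$. Let $\G$ be an open graph on $\Omega\times\Pi$ whose edges have compatible $\Omega$-coordinates, and let $\mathcal Y\subseteq\Omega\times\Pi$ consist of points with old $\Omega$-coordinate. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some meagre $\M\subseteq\Omega$, the set $\mathcal Y\sm(\M\times\Pi)$ is a countable union of independent sets.
\item There are an uncountable clique in $\mathcal Y$ and an old set $x^*$ such that $x^*\cap a_r=x$ for the $\Omega$-coordinate $(r,x)$ of each point of the clique.
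\end{enumerate}
\item\label{M6} In $W''$, let $\mathcal Y$ be a subset of a Polish space that carries an open graph $\G_I$ for each finite interval $I$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathcal Y$ is a countable union of sets $\mathcal Y'$, for each of which there is $k$ such that no two points of $\mathcal Y'$ are joined in $\G_I$ for $k$ disjoint intervals $I\subseteq\omega\sm k$.
\item There are an old grid and an uncountable subset of $\mathcal Y$, any two points of which are joined in $\G_I$ for all blocks $I$ of some group.
\end{enumerate}
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:forcing}. Richness lets old objects imitate new ones infinitely often.

\begin{lemma}[Guessing]\label{lem:guess}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item In a rich model, let $I_1<I_2<\cdots$ be finite sets. There is an old grid for which every thick set contains infinitely many $I_k$.
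\item In $W''$, let $(y_{l,i})_{l,i\in\omega}$ be a family of old reals and let $J\subseteq\omega$ be infinite. There is an old family $(y'_{l,i})$ such that, for each $l$, we have $y'_{l,i}=y_{l,i}$ for infinitely many $i\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comeagre many grids have infinitely many groups in which every block contains some $I_k$. This gives (a). For (b), the countable chain condition provides an old countable set containing all the $y_{l,i}$. Comeagre many families with values in this set are as required.
\end{proof}

\subsection{Matrices and liftings}

A \emph{matrix} $M$ will always have rows $M_n$ that are bounded in $\ell_1$. It acts on $\ell_\infty$ with norm $\norm M=\sup_n\norm{M_n}_1$. Put
\[
|M|_a=\limsup_n\norm{M_n1_a}_1,\qquad |M|=|M|_\omega .
\]
We call $M$ \emph{banded} if its entries are rational and each row and each column has finite support. Then $M$ acts on $c_0$ with essential norm $|M|$, and $|M|_a=\lim_k\norm{M1_{a\sm k}}$. In particular, if $|M|_a>\theta$, then $\norm{M1_{a\cap I}}>\theta$ for infinitely many successive intervals $I$. Conversely, the existence of such intervals gives $|M|_a\geq\theta$.

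\begin{lemma}\label{lem:tidy}
If $|M|_x\leq\theta$ for every finite $x$, then $|M-M'|\leq\theta$ for some banded matrix $M'$.
\end{lemma}

\begin{proof}
Delete the first $k_n$ entries of the $n$-th row, where $k_n\to\infty$ slowly enough. Approximate the rest within $2^{-n}$ by a finitely supported rational vector.
\end{proof}

We represent an old operator $T$ on $Z$ by an old linear map on $\ell_\infty$ that induces it, and denote this map by $T$ as well. More generally, let $S$ be a map from the old bounded sequences to $\ell_\infty$ that is linear over the old reals. For old $a\subseteq\omega$ and arbitrary $D\subseteq\omega$, put
\[
\norm S_{a,D}=\sup\Bigl\{\limsup_{n\in D}|Sf(n)|:f\text{ is old},\ |f|\leq1_a\Bigr\},\qquad \norm S_a=\norm S_{a,\omega}.
\]
A limit superior over a finite set is $0$. We say that $S$ is an \emph{operator on old vectors} if $\norm S_\omega<\infty$. The main example is $S=T-M$.

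\begin{lemma}\label{lem:norm}
In a rich model, $\norm M_a=|M|_a$ for every matrix $M$ and every old set $a$.
\end{lemma}

\begin{proof}
Clearly $\norm M_a\leq|M|_a$. Pass to a subsequence of rows along which $\norm{M_n1_a}_1\to|M|_a$ and $M_n1_a\to\mu$ coordinatewise. Given $\delta>0$, choose $k$ with $\norm{\mu1_{\omega\sm k}}_1<\delta$. Consider the sequences $f\in\{-1,1\}^a$ with $f\mu\geq0$ below $k$. Any finite initial part of such an $f$ can be continued by the signs of a late row $M_n$, far enough to ensure $Mf(n)>|M|_a-3\delta$. So this inequality holds infinitely often for comeagre many such $f$, and one of them is old.
\end{proof}

\begin{definition}\label{def:lifting}
Let $T$ be an old operator on $Z$. A banded matrix $M$ is an \emph{$\eps$-lifting} of $T$ if, for every old grid, every old thick set contains an old thick set $b$ with $\norm{T-M}_b\leq\eps$.
\end{definition}

This notion is absolute between models containing $W$ and $M$, since it quantifies only over old objects. Given finitely many liftings, we can shrink $b$ repeatedly and so use one set for all of them.

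\begin{lemma}[Uniqueness]\label{lem:unique}
In a rich model, any two $\eps$-liftings $A,B$ of $T$ satisfy $|A-B|\leq2\eps$ and $|A|\leq\norm T+\eps$.
\end{lemma}

\begin{proof}
Suppose that $|A-B|>\theta>2\eps$. By Lemma~\ref{lem:guess}(a), there is an old grid such that $|A-B|_b\geq\theta$ for all thick $b$. For a set $b$ that works for both liftings, Lemma~\ref{lem:norm} gives $|A-B|_b\leq2\eps$, a contradiction. The second estimate is proved in the same way.
\end{proof}

\section{Local reduction}\label{sec:local}

In this section we work in $W''$. Fix an old grid, an old thick set $a$, and an old tree in $a$ with thick branches. Let $S$ be an operator on old vectors with $\norm S_a\leq1$. Put $\eta=10^{-6}$ and $\theta=3\eta$. We shall lower the norm of $S$ by a fixed amount, by subtracting a matrix and shrinking $a$.

Call $D\subseteq\omega$ \emph{isolated for $r$} if $\norm S_{a\sm a_r,D}\leq\theta$. The first two lemmas show that on isolated coordinates $S$ behaves like a matrix.

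\begin{lemma}[Prediction]\label{lem:predict}
There are an old $r\in2^\omega$, a meagre set $\M\subseteq\mathcal P(a_r)$, and locally constant functions $F_{m,n}$, $m,n\in\omega$, from open subsets of $\mathcal P(a_r)$ to $[-1,1]$, with the following property. If $D$ is isolated for $r$ and $x\in\mathcal P(a_r)\sm\M$ is old, then for some $m$
\begin{equation}\label{eq:predict}
F_{m,n}(x)\text{ is defined for all }n\in D,\qquad \limsup_{n\in D}|F_{m,n}(x)-S1_x(n)|\leq3\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Y$ consist of the tuples $(r,x,D,g)$ in which $(r,x)\in\Omega$ is old, $D$ is isolated for $r$, and $g$ is $S1_x$ truncated to $[-1,1]$. Note that $g-S1_x\in c_0$. Join two tuples if their $\Omega$-coordinates are compatible and $|g(n)-g'(n)|>3\theta$ for some $n\in D\cap D'$.

Suppose that \ref{M5}(ii) holds. We may assume that $x^*\subseteq a$. For each point of the clique, $1_{x^*}-1_x$ is supported in $a\sm a_r$. So there is $k$ with
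\[
|S1_{x^*}(n)-g(n)|\leq\tfrac54\theta\qquad(n\in D\sm k).
\]
Two points of the clique have the same $k$ and have sequences $g$ that are within $3\theta$ of each other below $k$. These points are not joined, a contradiction.

Hence \ref{M5}(i) holds, with independent sets $\mathcal Y_m$. Let $\mathcal Y_{m,n}$ consist of the points of $\mathcal Y_m$ with $n\in D$. Consider the $\Omega$-coordinates of those points of $\mathcal Y_{m,n}$ that are compatible with no point of $\mathcal Y_{m,n}$. They are pairwise incompatible, so they form a nowhere dense set. Add all these sets to the meagre set given by \ref{M5}(i). By the Kuratowski--Ulam theorem and richness, its section $\M$ at some old $r$ is meagre.

Enumerate a countable dense subset of each $\mathcal Y_{m,n}$. Put $F_{m,n}(x)=g'(n)$, where $(r',x',D',g')$ is the first point of the enumeration that is compatible with $(r,x)$. For fixed $r$, compatibility with a given point is a clopen condition on $x$. So $F_{m,n}$ is locally constant on an open domain.

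If $D$ and $x$ are as in the statement, then $(r,x,D,g)$ lies in some $\mathcal Y_m$. For $n\in D$ it is compatible with a point of $\mathcal Y_{m,n}$, and hence with one from the dense subset. Since $\mathcal Y_m$ is independent, $|F_{m,n}(x)-g(n)|\leq3\theta$.
\end{proof}

Fix these $r$, $\M$ and $F_{m,n}$.

\begin{lemma}[Linearisation]\label{lem:linear}
There are matrices $M^l$, $l\in\omega$, of norm at most $3$ with the following property. If $D$ is isolated for $r$, then there are $l$ and a countable set $\Gamma$ of sequences such that every old $x\subseteq a_r$ satisfies
\[
\limsup_{n\in D}|(S-M^l)1_x(n)-\gamma(n)|\leq22000\,\theta\quad\text{for some }\gamma\in\Gamma .
\]
\end{lemma}

\begin{proof}
Identify $a_r$ with $\omega$, and write $[\rho]$ for the cylinder determined by $\rho\in2^{<\omega}$. For $\mu\in\ell_1$, say that a function $F$ is \emph{$K$-close to $\mu$ on $[\rho]$} if $F(x)-\mu(x)$ stays within $K\theta$ of a constant on the part of $[\rho]$ where $F$ is defined. Put $K=2400$. For each pair $(m,\rho)$ define a matrix $M^{m,\rho}$ as follows. Its $n$-th row is a vector of norm at most $3$ to which $F_{m,n}$ is $K$-close on $[\rho]$, if there is one, and is $0$ otherwise. These are the matrices $M^l$.

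Fix an isolated $D$. Let $\mathcal A_m$ be the set of old $x\notin\M$ that satisfy \eqref{eq:predict}.

\smallskip
\emph{Claim.} Let $\mathcal B_1\subseteq\mathcal A_{m_1}$ and $\mathcal B_2\subseteq\mathcal A_{m_2}$ be nonmeagre. There are arbitrarily long $\rho_1,\rho_2$ of equal length, with $\mathcal B_i$ dense and nonmeagre in $[\rho_i]$, such that the following holds for all large $n\in D$. There is one vector $\mu$, with $\norm\mu_1\leq3$, to which $F_{m_i,n}$ is $K$-close on $[\rho_i]$ for both $i=1,2$.
\smallskip

The set $\mathcal B_1\times\mathcal B_2$ is nonmeagre. The maps $(x,y)\mapsto x\cup y$ and $(x,y)\mapsto x\cap y$ are continuous and open, so they avoid $\M$ on a comeagre set. Also $1_x+1_y=1_{x\cup y}+1_{x\cap y}$. Hence there are $m_3,m_4,n_0$ such that
\begin{equation}\label{eq:modular}
|F_{m_1,n}(x)+F_{m_2,n}(y)-F_{m_3,n}(x\cup y)-F_{m_4,n}(x\cap y)|\leq13\theta\qquad(n\in D\sm n_0)
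\end{equation}
for a nonmeagre set of pairs in $\mathcal B_1\times\mathcal B_2$. This set is dense and nonmeagre in some $[\rho_1]\times[\rho_2]$, where $\rho_1,\rho_2$ have the same length $k_0$, as large as we wish.

Fix $n\in D\sm n_0$. The four functions are locally constant, so \eqref{eq:modular} holds on the dense open subset of $[\rho_1]\times[\rho_2]$ where they are all defined. For $k>k_0$ choose $\sigma,\sigma'\subseteq\omega\sm k$ such that this subset contains $(\rho_1\cup\tau\cup\sigma,\,\rho_2\cup\tau'\cup\sigma')$ for all $\tau,\tau'\subseteq[k_0,k)$. Put
\[
G_k(\tau)=F_{m_1,n}(\rho_1\cup\tau\cup\sigma),\qquad H_k(\tau')=F_{m_2,n}(\rho_2\cup\tau'\cup\sigma').
\]
For disjoint $\tau,\tau'$, the last two terms of \eqref{eq:modular} depend only on $\tau\cup\tau'$. Therefore
\[
|G_k(\tau)+H_k(\tau')-G_k(\tau\cup\tau')-H_k(\varnothing)|\leq26\theta .
\]
Taking $\tau=\varnothing$ shows that $H_k-H_k(\varnothing)$ is within $26\theta$ of $G_k-G_k(\varnothing)$. It follows that the latter is additive up to $52\theta$. By Theorem~\ref{th:KR}, both are within $K\theta$ of an additive function $\mu_k$, and $\norm{\mu_k}_1\leq2+2K\theta\leq3$.

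Pass to a subsequence along which $\mu_k\to\mu$ coordinatewise and $G_k(\varnothing)$, $H_k(\varnothing)$ converge. If $x\in[\rho_1]$ is in the domain of $F_{m_1,n}$, then $F_{m_1,n}(x)=G_k(x\cap[k_0,j))$ for all large $j$ and all $k\geq j$. Letting $k\to\infty$ and then $j\to\infty$ shows that $F_{m_1,n}$ is $K$-close to $\mu$ on $[\rho_1]$. The same argument applies to $F_{m_2,n}$. This proves the claim.

\smallskip
Some $\mathcal A_m$ is nonmeagre. So the claim gives $(m,\rho)$ such that $\mathcal A_m\cap[\rho]$ is nonmeagre and $F_{m,n}$ is $K$-close on $[\rho]$ to the $n$-th row of $M=M^{m,\rho}$ for all large $n\in D$. Call a pair $(m',\rho')$ \emph{good} if $F_{m',n}$ is $3K$-close to $M_n$ on $[\rho']$ for all large $n\in D$.

Let $\mathcal B_1\subseteq\mathcal A_{m_1}$ be any nonmeagre set. Apply the claim with $\mathcal B_2=\mathcal A_m\cap[\rho]$, obtaining $[\rho_2]\subseteq[\rho]$. For large $n\in D$, the function $\mu-M_n$ has oscillation at most $4K\theta$ on a dense subset of $[\rho_2]$, and hence on $[\rho_2]$. It has the same oscillation on $[\rho_1]$. Thus $(m_1,\rho_1)$ is good, and $[\rho_1]$ meets $\mathcal B_1$.

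Consequently, outside a meagre set $\M'$, every old $x$ lies in $\mathcal A_{m'}\cap[\rho']$ for a good pair. For such an $x$, the sequence $(S-M)1_x$ is asymptotically within $(3K+3)\theta$, on $D$, of a sequence that depends only on the pair.

Finally, let $x$ be any old set. For comeagre many pairs $(e,y)$, none of
\[
y,\qquad x'=(x\cap e)\cup(y\sm e),\qquad x''=(x\sm e)\cup(y\cap e)
\]
belongs to $\M'$. Choose an old such pair. Since $1_x=1_{x'}+1_{x''}-1_y$ and $3(3K+3)\leq22000$, the lemma follows.
\end{proof}

The remainder $S-M^l$ need not be small, but it can be large on only finitely many of a sequence of disjoint sets.

\begin{lemma}[Removing the remainder]\label{lem:remainder}
Let $D$ and $l$ be as in Lemma~\ref{lem:linear}. If $(b_i)$ is an old sequence of disjoint subsets of $a_r$, then $\norm{S-M^l}_{b_i,D}\leq10^5\theta$ for all but finitely many $i$.
\end{lemma}

\begin{proof}
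Put $R=S-M^l$ and $\delta=22000\,\theta$, and suppose that the conclusion fails. Every old $f$ with $|f|\leq1_{b_i}$ is a uniform limit of convex combinations of differences of old indicators. So for infinitely many $i$ there is an old $x_i\subseteq b_i$ with $\limsup_{n\in D}|R1_{x_i}(n)|>2\delta$. By Lemma~\ref{lem:guess}(b), we may assume that the sequence $(x_i)$ is old and that this inequality holds for all $i$ in an infinite set $J$.

For old $e\subseteq\omega$ put $x_e=\bigcup_{j\in e}x_j$. For $i\in J$, let $\nu_i(e)$ be the limit of $R1_{x_e}$ along a free ultrafilter on $D$, chosen so that $|\nu_i(\{i\})|>2\delta$. The function
\[
e\mapsto\nu_i(e)-\sum_{j\in e}\nu_i(\{j\})
\]
is bounded and finitely additive on the old sets, and vanishes on finite sets. Its variation therefore vanishes on all but countably many members of any almost disjoint family of old sets.

By Lemma~\ref{lem:guess}(a), there is an old tree all of whose branches meet $J$ infinitely. So it has an old branch $w$ such that $\nu_i(e)=\sum_{j\in e}\nu_i(\{j\})$ for all $i\in J$ and all old $e\subseteq w$.

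By richness, there is $\gamma\in\Gamma$ that approximates $R1_{x_e}$ for a set of old $e$ that is dense in some cylinder of $\mathcal P(w)$. Each of the continuous functions $e\mapsto\sum_{j\in e}\nu_i(\{j\})$ then has oscillation at most $2\delta$ on this cylinder. Hence $|\nu_i(\{i\})|\leq2\delta$ for all large $i\in w\cap J$, a contradiction.
\end{proof}

It remains to produce isolated coordinates. If $f$ and $h$ are old and disjointly supported, with $|f|,|h|\leq1_a$, then $|h\pm f|\leq1_a$. Choosing the sign at each coordinate gives
\begin{equation}\label{eq:interference}
\limsup_n\bigl(|Sh(n)|+|Sf(n)|\bigr)\leq1 .
\end{equation}
Thus a coordinate that is nearly normed by $h$ suffers almost no interference from outside the support of $h$.

\begin{lemma}[Norm reduction]\label{lem:reduce}
There are an old thick set $b\subseteq a$ and a matrix $M$ with $\norm{S-M}_b\leq1-\eta/12$.
\end{lemma}

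\begin{proof}
Choose an old family $(b_{l,i})$ of disjoint thick subsets of $a_r$. We claim that for some $(l,i)$, every old $h$ with $|h|\leq1_{b_{l,i}}$ satisfies
\begin{equation}\label{eq:correlate}
Sh(n)>1-\eta\ \Longrightarrow\ M^lh(n)\geq\tfrac12\qquad\text{for all large }n.
\end{equation}
Otherwise choose a counterexample $h_{l,i}$ for each pair. By Lemma~\ref{lem:guess}(b), we may assume that the family $(h_{l,i})$ is old, that $|h_{l,i}|\leq1_{b_{l,i}}$, and that for each $l$ infinitely many $h_{l,i}$ are counterexamples. Put
\[
h=\sum_{l,i}h_{l,i},\qquad D=\{n:Sh(n)>1-3\eta\}.
\]
By \eqref{eq:interference}, $D$ is isolated for $r$. By \eqref{eq:interference} applied to $h_{l,i}$ and $h-h_{l,i}$, the set $D$ contains all but finitely many $n$ with $Sh_{l,i}(n)>1-\eta$. So for every $l$ there are infinitely many $i$ with
\[
\norm{S-M^l}_{b_{l,i},D}\geq\tfrac12-\eta>10^5\theta .
\]
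This contradicts Lemma~\ref{lem:remainder} and proves the claim.

For this pair put $b=b_{l,i}$ and $M=(\eta/6)M^l$. Let $h$ be old with $|h|\leq1_b$. Where $Sh(n)>1-\eta$, we have $(S-M)h(n)\leq1-\eta/12+o(1)$ by \eqref{eq:correlate}. Elsewhere $(S-M)h(n)\leq1-\eta+\eta/2$. Applying this also to $-h$ completes the proof.
\end{proof}

\begin{proposition}[Local reduction]\label{prop:local}
Let $T$ be an old operator on $Z$ and let $0<\eps<1$. For every old grid and old thick set $a$, there are an old thick set $b\subseteq a$ and a banded matrix $A\in W''$ with $\norm{T-A}_b\leq\eps$ and $\norm A\leq\norm T+1$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:reduce} finitely many times, each time to the normalised remainder. This gives an old thick $b$ and a matrix $M=M1_b$ with $\norm{T-M}_b\leq\eps/2$. Since $T$ maps $c_0$ into $c_0$, we have $|M|_x\leq\eps/2$ for every finite $x$. Lemma~\ref{lem:tidy} gives a banded $A=A1_b$ with $\norm{T-A}_b\leq\eps$. By Lemma~\ref{lem:norm}, $|A|\leq\norm T+\eps$. Now replace finitely many rows of $A$ by $0$.
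\end{proof}

\section{Global reduction and proof of the main theorems}\label{sec:global}

\subsection{Global reduction}

The local matrices agree approximately where their domains overlap. We now replace them by a single matrix.

\begin{proposition}[Global reduction]\label{prop:global}
Let $0<\eps<1$. Every old operator $T$ on $Z$ has a $15\eps$-lifting in $W''$.
\end{proposition}

\begin{proof}
Let $\mathcal Y$ consist of the pairs $(w,A)$ in which $w$ is old, $A$ is banded, $\norm A\leq\norm T+1$ and $\norm{T-A}_w\leq\eps$. By Lemma~\ref{lem:norm}, any two such pairs satisfy
\begin{equation}\label{eq:coherent}
|A-A'|_{w\cap w'}\leq2\eps .
\end{equation}
Regard $A$ as a sequence of columns, each from a countable discrete set. Join two pairs in $\G_I$ if $\norm{(A-A')1_{I\cap w\cap w'}}>6\eps$. These graphs are open.

Suppose that \ref{M6}(ii) holds. By Proposition~\ref{prop:local}, there is $(b,B)\in\mathcal Y$ with $b$ thick for the grid in question. By \eqref{eq:coherent}, each point $(w,A)$ of the uncountable set has some $k$ with
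\[
\norm{(A-B)1_{(b\cap w)\sm k}}\leq3\eps .
\]
We may take $k$ to be the first point of a group, so late that every group from there on has a block inside $b$. Two of the points have the same $k$ and the same first $k$ columns. They are not joined in $\G_I$ if $I\subseteq k$ or $I\subseteq b\sm k$. Every group has a block of one of these two kinds, a contradiction. So \ref{M6}(i) holds.

Call a subset of $\mathcal Y$ \emph{large} if, for every sequence of successive intervals, it has a point $(w,A)$ such that $w$ contains infinitely many of them. The set $\mathcal Y$ is large, by Lemma~\ref{lem:guess}(a) and Proposition~\ref{prop:local}. A diagonal argument shows that a countable union of sets that are not large is not large. Moreover, a large set has some $k_0$ such that each interval $[k_0,l)$ is contained in one of its sets $w$. Otherwise there would be successive intervals, none of which is contained in any such $w$.

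Let $\mathcal Y'$ be a large piece given by \ref{M6}(i). Choose $(w_l,A^l)\in\mathcal Y'$ with $w_l\supseteq[k_0,l)$. Passing to a subsequence, assume that $A^l$ converges entrywise to a matrix $M$. Every $(w,A)\in\mathcal Y'$ satisfies
\begin{equation}\label{eq:tail}
\norm{(M-A)1_{w\sm k}}\leq6\eps\quad\text{for some }k .
\end{equation}
Indeed, otherwise $\norm{(M-A)1_{I\cap w}}>6\eps$ for infinitely many successive intervals $I$. For any finitely many of them beyond $k_0$, the pairs $(w,A)$ and $(w_l,A^l)$ are then joined in $\G_I$ once $l$ is large. This contradicts the choice of $\mathcal Y'$.

Pass to a large subset $\mathcal Y''\subseteq\mathcal Y'$ on which $k$ in \eqref{eq:tail} is constant. Choose $k_1\geq k$ such that every $[k_1,l)$ is contained in one of its sets $w$. Since the matrices $A$ are banded, \eqref{eq:tail} gives $|M|_x\leq6\eps$ for all finite $x\subseteq\omega\sm k_1$. Lemma~\ref{lem:tidy}, applied to $M1_{\omega\sm k_1}$, gives a banded $M'$ with
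\[
|M'-A|_w\leq12\eps\qquad\text{for all }(w,A)\in\mathcal Y''.
\]

Now let $(b,B)\in\mathcal Y$ be arbitrary. If $|M'-B|_b>14\eps$, then by largeness $|M'-B|_{b\cap w}>14\eps$ for some $(w,A)\in\mathcal Y''$. This contradicts the last estimate and \eqref{eq:coherent}. Therefore $\norm{T-M'}_b\leq15\eps$. By Proposition~\ref{prop:local}, $M'$ is a $15\eps$-lifting.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:lifting}]
By Proposition~\ref{prop:global} and \ref{M4}, some condition $q\in\mathbb K$ forces over $W'$ that a name $\dot A$ is an $\eps/4$-lifting of $T$. Force with $\mathbb K\times\mathbb K$ below $(q,q)$. The extension is rich, so Lemma~\ref{lem:unique} applies to the two interpretations of $\dot A$. Hence some $(q_1,q_2)$ forces that their rows, beyond a fixed $n_0$, are within $3\eps/4$ of each other.

In $W'$, choose a decreasing sequence below $q_2$ that decides a bound for $\norm{\dot A}$, and every row and column of $\dot A$. It determines a banded matrix $B\in W'$, and $q_1$ forces $|\dot A-B|\leq3\eps/4$. So $q_1$ forces that $B$ is an $\eps$-lifting. By absoluteness, it is one.
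\end{proof}

We now work in $W'$, where \ref{M2} makes liftings approximately multiplicative.

\begin{lemma}[Products]\label{lem:product}
Let $\Phi,\Psi$ be old operators on $Z$ of norm at most $K$, where $K\geq1$. Let $A,B$ be $\eps$-liftings of $\Phi,\Psi$, where $\eps\leq1$, and let $L$ be a $0$-lifting of $\Psi\Phi$. Then $|BA-L|\leq4K\eps$.
\end{lemma}

\begin{proof}
Suppose that $|BA-L|>\theta>4K\eps$. By \ref{M2}, there are old sequences of intervals $I_k\subseteq J_k$, with the $J_k$ successive, such that $\norm{(BA-L)1_{I_k}}>\theta$ and $A$ maps vectors supported in $I_k$ to vectors supported in $J_k$. Use the $J_k$ as the blocks of a grid. Choose an old thick set $w$ that works for all three liftings, and let $b$ be the union of those $I_k$ for which $J_k\subseteq w$. Then $|BA-L|_b\geq\theta$.

Let $f$ be old with $|f|\leq1_b$, and put $g=1_w\Phi f$, which is old. Since $Af$ is supported in $w$, the vector $g$ is within $\eps$ of both $\Phi f$ and $Af$ in the norm of $Z$. In that norm, $Lf=\Psi\Phi f$ and
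\[
\norm{\Psi\Phi f-\Psi g}\leq K\eps,\qquad\norm{\Psi g-Bg}\leq K\eps,\qquad\norm{Bg-BAf}\leq(K+1)\eps .
\]
The last estimate uses Lemma~\ref{lem:unique}. Lemma~\ref{lem:norm} now gives $|BA-L|_b\leq4K\eps$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We show that the statement holds in $W$. For an old $f\in\ell_\infty$ put
\[
P[f]=\bigl[1_C\,(f-\lim\nolimits_{\U}f)\bigr].
\]
Since $\U$ is a P-point, $f$ converges to $\lim_\U f$ on some $u\in\U$. We may then replace $C$ by $C\sm u$ in this formula. So, by \ref{M1}, $P$ is an old operator on $Z$. It has norm at most $2$, and $P^2=P$ because $\lim_\U$ vanishes on its range. Put $X=PZ$ and $Y=(I-P)Z$. If $C\sm u$ is infinite, the classes supported in it form a complemented copy of $Z$ in $X$.

Fix $n\geq1$ and identify $Z^n$ with $Z$ through an old bijection between $\omega\times n$ and $\omega$. Let $Q$ be the sum of $n$ copies of $P$, and put $E=1_{C\times n}$. Every old thick set contains $n+1$ disjoint old thick sets. One of them, say $b$, has none of its $n$ sections in $\U$, and then $\norm{Q-E}_b=0$. So $E$ is a $0$-lifting of $Q$.

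Suppose that $X^n\simeq Z$ in $W$. Then there are old operators $\Phi,\Psi$ on $Z$, of norm at most some $K\geq1$, with
\[
\Psi\Phi=I,\qquad\Phi\Psi=Q .
\]
Choose a rational $\eps>0$ such that $\delta=4K\eps$ satisfies $((K+1)^2+3)\delta<1$. By Theorem~\ref{th:lifting}, $\Phi$ and $\Psi$ have $\eps$-liftings $A$ and $B$ in $W'$. Lemma~\ref{lem:product} gives $|BA-I|\leq\delta$ and $|AB-E|\leq\delta$. Hence
\[
|EAB-E|\leq\delta<1,\qquad|BEA-I|\leq|B|\,|A|\,\delta+|(BA)^2-I|<1 .
\]
It follows that $EA\colon c_0\to c_0(C\times n)$ is a Fredholm operator. Both estimates hold for every $\eps$-lifting $A$ of $\Phi$, and they pass to convex combinations. So the index $j$ of this operator does not depend on the choice of $A$.

Let $\varphi(C')$ say that, for every $\eps$-lifting $A$ of $\Phi$, the operator
\[
1_{C'\times n}A\colon c_0\to c_0(C'\times n)
\]
has index $j$. This formula has old parameters, among them the set of old reals, and $\varphi(C)$ holds in $W'$. Replacing $C$ by $C\triangle\{k\}$ adds or deletes exactly $n$ coordinates of the target, and so changes the index by $\pm n$. Thus $\varphi(C\triangle\{k\})$ fails for every $k$. This contradicts \ref{M3}.

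The sum of $n$ copies of $I-P$ has the $0$-lifting $1_{(\omega\sm C)\times n}$, so the same argument applies to $Y^n$.
\end{proof}

\section{The forcing construction}\label{sec:forcing}

We now prove Proposition~\ref{prop:models}. The ground model $V$ satisfies GCH and $\diamondsuit$ on the ordinals below $\omega_2$ of cofinality $\omega_1$.

\subsection{The iteration and its symmetries}

We define a finite support iteration $(\mathbb P''_\alpha)_{\alpha\leq\omega_2}$ of ccc posets of size at most $\aleph_1$. It begins by adding a Cohen set $C\subseteq\omega$. Stage $\alpha$ consists of five steps.
\begin{enumerate}
\item Force with a poset $\mathbb L_\alpha\in W_\alpha$, specified in Section~\ref{sec:dichotomies}.
\item Force with a poset $\mathbb K_\alpha$, also specified there. Then force with the amoeba poset for category, which makes the union of all previously coded meagre Borel sets meagre.
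\item Add a Cohen real.
\item Take a free ultrafilter $\U_\alpha\in W_\alpha$ containing $u_\xi$ for all $\xi<\alpha$. Add a pseudo-intersection $u_\alpha$ of it by Mathias--Prikry forcing.
\item Choose a finite set $s_\alpha\subseteq\omega$, by the forcing with one atom for each such set.
\end{enumerate}
Let $\mathbb P'_\alpha$ be the iteration obtained by omitting all steps~(2), and let $\mathbb B_\alpha$ be its completion. Write $W'_\alpha\subseteq W''_\alpha$ for the two extensions and $G$ for the generic filter on $\mathbb B_{\omega_2}$. The models $W_\alpha$ are defined together with the iteration, as follows.

Each finite $t\subseteq\omega$ acts on $\mathbb B_\alpha$ by an automorphism. It replaces $C$ by $C\triangle t$ and each $s_\xi$ by $s_\xi\triangle(t\sm u_\xi)$, and it fixes the generic filters of steps (1), (3) and (4). Let $\mathbb A_\alpha$ be the complete subalgebra of elements fixed by all $t$, and put $W_\alpha=V[G\cap\mathbb A_\alpha]$. The posets in steps (1), (3) and (4) are given by $\mathbb A_\alpha$-names for orders on sets of ordinals. So the action extends over each of these steps. It extends over step~(5) by permuting the atoms, and over limit stages by taking unions.

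Write $G^t$ for the image of $G$ under $t$, and drop the index $\omega_2$ to obtain $W\subseteq W'\subseteq W''$. Every real of one of these models appears in the corresponding model at some stage below $\omega_2$. CH holds at all such stages. A set of ordinals is old if it has a name that is invariant under the action.

The two iterations use the same posets outside step~(2). Hence $\mathbb P'_\alpha$ is a complete subforcing of $\mathbb P''_\alpha$, and the part of $G$ beyond stage $\beta$ is generic over $W''_\beta$. By the product lemma,
\begin{equation}\label{eq:quotient}
W''_\beta=W'_\beta[H],\ \text{where $H$ is $W'$-generic for a poset $\mathbb K\in W'_\beta$ of size $\leq\aleph_1$.}
\end{equation}
In particular, a real of $W'$ that is Cohen over $W'_\beta$ is Cohen over $W''_\beta$.

\begin{proof}[Proof of \ref{M1}--\ref{M4}]
The sets $u_\alpha$ and $c_\alpha=(C\sm u_\alpha)\triangle s_\alpha$ have invariant names, so the sequence of these pairs is old. The $u_\alpha$ decrease modulo finite sets, and $u_\alpha$ decides every subset of $\omega$ in $W_\alpha$. Together with the cofinite sets they therefore generate a P-point $\U$ in $W$. If $u\in\U$ almost contains $u_\alpha$, then $c_\alpha\sm u$ differs finitely from $C\sm u$. Since $C$ is a Cohen set and $\U$ contains the set of even or of odd numbers, \ref{M1} follows.

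Each element of $G\cap\mathbb B_\beta$ is implied by finitely many true statements of three kinds: a bit of $C$ has a given value; a given ordinal lies in the generic filter of a step (1), (3) or (4); a set $s_\xi$ has a given value. All these statements survive the action of $t$ if $t$ avoids the bits mentioned and is contained in each $u_\xi$ mentioned. Hence, for $\beta<\omega_2$,
\begin{equation}\label{eq:recurrence}
\text{each }b\in G\cap\mathbb B_\beta\text{ has some }u\in\U_\beta\text{ with }b\in G^t\text{ for all finite }t\subseteq u .
\end{equation}
Apply this to the Boolean value of $\varphi(\dot C)$, using invariant names for the parameters. Since $V[G^{\{k\}}]=W'$, we obtain \ref{M3}.

For \ref{M2}, let $g\in W'_\beta$ be increasing, and let $g^t$ be the interpretation of its name by $G^t$. Apply \eqref{eq:recurrence} to the filters $G^t$ with $t\subseteq m$. In $W'_\beta$ we obtain sets $v_m\in\U_\beta$ such that
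\[
g^{t\cup t'}(m)=g^t(m)\qquad(t\subseteq m,\ t'\subseteq v_m\sm m\text{ finite}).
\]
Any Mathias--Prikry condition can have its infinite part shrunk into $v_m\sm m$, for any $m$ above its stem. So $u_\beta\sm m\subseteq v_m$ for infinitely many $m$. For these $m$, the set
\[
\Sigma_m=\{g^t(m):t\subseteq u_\beta\text{ finite}\}
\]
is finite. Now $\{G^t:t\subseteq u_\beta\}$ is the set of those filters in the orbit of $G$ that give $s_\beta$ its actual value $s$. With $s$ regarded as a constant, this description is invariant. Hence the sequence $(\Sigma_m)$ is old. The function that sends $m$ to the maximum of the first finite $\Sigma_{m'}$ with $m'\geq m$ is old and dominates $g$.

The Cohen real from step~(3) is old and is generic over $W''_\alpha$. So $W'$ and $W''$ are rich. Let $\mathbb K$ be as in \eqref{eq:quotient}. A $\mathbb K\times\mathbb K$-name for a real has size at most $\aleph_1$, so it belongs to some $W'_\gamma$. By the product lemma, an old Cohen real added after stage $\gamma$ is Cohen over its interpretation. This proves \ref{M4}.
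\end{proof}

\subsection{The two dichotomies}\label{sec:dichotomies}

We use $\diamondsuit$ in the usual way to guess names for instances of \ref{M5} and \ref{M6}, together with a condition forcing that alternative~(i) fails. In the case of \ref{M5}, the tree is given by an invariant name. At stages without such a guess, $\mathbb L_\delta$ and $\mathbb K_\delta$ are trivial.

If \ref{M6}(i) fails, then no sequence of closed sets with the property in (i) covers $\mathcal Y$. If \ref{M5}(i) fails, then by the amoeba steps:
\begin{enumerate}[label=$(\ast)$]
\item for every $\beta$ and every countable family of closed independent sets, some point of $\mathcal Y$ lies outside these sets and has an old $\Omega$-coordinate that is Cohen over $W''_\beta$.
\end{enumerate}
Both statements assert a witness for each real and each stage. So they reflect to $W''_\delta$ and $\mathcal Y\cap W''_\delta$ for all $\delta$ of cofinality $\omega_1$ in a club, with $\beta<\delta$ and with $\Omega$-coordinates in $W_\delta$. Take such a $\delta$ at which the guess is correct. It suffices to arrange alternative~(ii) at this stage. Where the reflected statement is false, we let $\mathbb K_\delta$ be trivial.

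\begin{proof}[Proof of \ref{M6}]
Let $\mathbb L_\delta$ be the countable poset of finite initial sequences of groups. It adds an old grid. Join two points if they are joined in $\G_I$ for all blocks $I$ of some group of this grid. This is an open graph.

Suppose that $\mathcal Y\cap W''_\delta$ becomes a countable union of independent sets. Then in $W''_\delta$ it is covered by countably many sets $\mathcal Y'$, each forced to be independent by some condition $q$. Let $k$ exceed the number of groups of $q$ and all points of its blocks. If two points of $\mathcal Y'$ were joined in $\G_I$ for $k$ disjoint intervals beyond $k$, we could extend $q$ by a group of such intervals and force an edge. So (i) holds in $W''_\delta$, a contradiction. Theorem~\ref{th:To} now provides $\mathbb K_\delta$.
\end{proof}

For \ref{M5} we must add the set $x^*$ by a poset in $W_\delta$, although the graph may not be old. We use the following standard lemma, whose argument also underlies Theorem~\ref{th:To}.

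Let $(N_i)_{i<\omega_1}$ be an increasing chain of countable elementary submodels of $H(\omega_1)$ that covers the reals. Let $\G_1,\dots,\G_n$ be open graphs on Polish spaces, coded in $N_0$. Call $(y_1,\dots,y_n)$ \emph{spread above $i$} if there are $i\leq i_1<\dots<i_n$ such that each $y_k$ belongs to $N_{i_k+1}$ but to no closed $\G_k$-independent set coded in $N_{i_k}$.

\begin{lemma}\label{lem:spread}
If a set $\mathcal K$ of $n$-tuples contains tuples spread above every $i<\omega_1$, then two of its members are joined in every coordinate.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The closure $\overline{\mathcal K}$ is coded in some $N_i$. If $(y_1,\dots,y_n)\in\mathcal K$ is spread above $i$, then the section of $\overline{\mathcal K}$ at $(y_1,\dots,y_{n-1})$ is closed, is coded in $N_{i_n}$, and contains $y_n$. So it is not independent. It therefore meets two basic open sets $O,O'$ with $O\times O'\subseteq\G_n$.

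One pair $(O,O')$ occurs for tuples spread above every $i$. Apply the induction hypothesis to the set of $(n-1)$-tuples whose sections meet both $O$ and $O'$. This gives two members of $\overline{\mathcal K}$ that are joined in every coordinate. As the graphs are open, there are two such members of $\mathcal K$.
\end{proof}

\begin{proof}[Proof of \ref{M5}]
Working in $V$, and using CH and the countable chain condition, choose recursively for $i<\omega_1$:
\begin{itemize}
\item a name for a model $N_i$ as above, computed in $W''_\delta$, where $N_0$ contains the codes of the tree and of $\G$;
\item an ordinal $\beta_i<\delta$ such that $N_i\subseteq W''_{\beta_i}$ is forced and the name of the tree is an $\mathbb A_{\beta_i}$-name;
\item a name for a point $v_i\in\mathcal Y$ given by $(\ast)$ for $\beta_i$ and the closed independent sets coded in $N_i$, defined wherever the reflected form of $(\ast)$ holds;
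\item countably many $\mathbb A_\delta$-names for points of $\Omega$, one of which is forced to give the $\Omega$-coordinate $z_i$ of $v_i$ whenever $v_i$ is defined.
\end{itemize}
We put $v_i$ and the values of the names in the last item into $N_{i+1}$.

Let $\mathcal V_i$ be the set of those values that are Cohen over $W'_{\beta_i}$. The action preserves the model $W'_{\beta_i}$, so $(\mathcal V_i)_{i<\omega_1}\in W_\delta$. Moreover $z_i\in\mathcal V_i$. By \eqref{eq:quotient}, all points of $\mathcal V_i$ are Cohen over $W''_{\beta_i}$. Hence they avoid every closed set of pairwise incompatible points that is coded in $N_i$.

Let $\mathbb L_\delta$ consist of the finite partial functions on $\omega_1$ that assign to $i$ a point of $\mathcal V_i$ and a \emph{colour} in $\omega$, in such a way that points of the same colour are compatible. It is ordered by extension and belongs to $W_\delta$.

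This poset is ccc in $W''_\delta$. Given uncountably many conditions, thin them out so that their domains form a $\Delta$-system, they agree on the root, and corresponding positions outside the root have the same colour. Since compatibility is open, we can also arrange that points in different positions of the same colour are compatible, even when they come from different conditions. By Lemma~\ref{lem:spread}, two of the conditions have compatible points in all corresponding positions outside the root. Their union is a condition.

Now assume that the $v_i$ are defined. Any condition can be extended by assigning to a large $i$ the point $z_i$ and an unused colour. So for some colour $c$, the set
\[
\mathcal Y_c=\{v_i:\text{the generic function assigns }(z_i,c)\text{ to }i\}
\]
is uncountable. It has no uncountable independent subset. Indeed, suppose that such a subset is forced to exist. For uncountably many $i$, take a condition that assigns $(z_i,c)$ to $i$ and forces $v_i$ into the subset. Repeat the preceding argument, with $i$ in a fixed position outside the root. In that position use the point $v_i$ and the graph $\G$, whose edges imply compatibility. We obtain a condition that forces an edge into the subset, a contradiction.

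Theorem~\ref{th:To} provides a poset $\mathbb K_\delta$ adding an uncountable clique in $\mathcal Y_c$. Let $x^*$ be the union of the sets $x$ over all points $(r,x)$ that receive the colour $c$. It is old, because the generic filter on $\mathbb L_\delta$ is old. These points are pairwise compatible, so $x^*\cap a_r=x$ for each of them. This is alternative~(ii).
\end{proof}

\section{Final discussion and open questions}\label{sec:final}

The first half of the argument of Drewnowski and Roberts holds in ZFC, and hence in $W$. What fails there is the decomposition method: $X$ and $\ell_\infty/c_0$ contain complemented copies of each other, and only an index tells them apart.

Our projection depends on a set $C$ that $W$ can see only outside the members of an ultrafilter. We know of no substitute for it under forcing axioms.

\begin{question}
Is $\ell_\infty/c_0$ primary under the proper forcing axiom?
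\end{question}

In the positive direction, the argument of \cite{DR} needs an infinite sum of copies of the space.

\begin{question}
Can $\ell_\infty/c_0$ be primary without being isomorphic to its $\ell_\infty$-sum? In particular, is it primary in the Cohen model?
\end{question}

\end{document}
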